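# Continuity of Lyapunov exponents and non-perturbative localization for the skew-shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every frequency, including every frequency of bounded type, all Lyapunov exponents of analytic cocycles over the skew-shift depend continuously on the cocycle. The cocycles may have any dimension and may be singular. We also prove large deviation estimates without a coupling assumption, and show that a positive Lyapunov exponent implies Anderson localization for almost all frequencies and phases. For trigonometric potentials the frequency can be fixed. In particular, the golden-mean skew-shift with potential $2\lambda\cos 2\pi y$ is localized for every $\lambda>1$ and almost every phase.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and let $\alpha$ be irrational. The skew-shift $T(x,y)=(x+\alpha,y+x)$ is uniquely ergodic on $\mathbb T^2$, and
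$$T^j(x,y)=\Big(x+j\alpha,\ y+jx+\tbinom j2\alpha\Big).$$
Let $\mathcal A_\rho$ be the space of bounded holomorphic $\mathbb Z^2$-periodic maps $A:\{|\operatorname{Im}x|,|\operatorname{Im}y|<\rho\}\to\mathbb C^{d\times d}$, with the supremum norm. Put
$$A_n(z)=A(T^{n-1}z)\cdots A(z),\qquad u_n=\tfrac1n\log\|A_n\|.$$
Let $L_1\ge\dots\ge L_d\ge-\infty$ be the Lyapunov exponents, and set $L_{d+1}=-\infty$.

The main example comes from the operator
$$(H_{\alpha,z}\psi)(j)=\psi(j+1)+\psi(j-1)+v(T^jz)\psi(j),$$
with $v:\mathbb T^2\to\mathbb R$ analytic. Its cocycle is $\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}$, with top exponent $L(\alpha,E)$. We call $H$ *localized on* $U\subset\mathbb R$ if every polynomially bounded solution of $H\psi=E\psi$ with $E\in U$ decays exponentially. By Schnol's theorem, the spectrum in $U$ is then pure point.

### Previous results

For circle rotations there is a non-perturbative theory. Positive exponents imply localization for almost every frequency (Bourgain–Goldstein [BG]; Jitomirskaya [J] treats the cosine at every Diophantine frequency). The exponents are continuous (Goldstein–Schlag [GS], Bourgain–Jitomirskaya [BJ], Avila–Jitomirskaya–Sadel [AJS]).

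For analytic potentials over the skew-shift, the corresponding results require large coupling.

- Bourgain, Goldstein and Schlag [BGS] proved large deviations, continuity in $E$, and localization for most $(\alpha,z)$, for $\lambda v$ with $\lambda$ large. Klein [K] extended this to Gevrey potentials.
- Tao [T] gives continuity and almost-every-frequency localization for $\lambda f(y)$, with $\lambda$ above a large threshold independent of the frequency. Wang, Peng and Piao [WPP] prove large deviations and continuity for vector skew-shifts, again at large coupling.
- Chan, Goldstein and Schlag [CGS] assume only $L>0$, but must discard a set of energies.
- Han, Lemm and Schlag [HLS] treat moderate coupling by *assuming* a large deviation estimate at an initial scale. They point out that no a priori estimate is known.

Shi and Wen [SW] recently proved localization at all couplings for the unbounded potential $\tan\pi(\theta+j^2\alpha)$, for almost every $(\theta,\alpha)$. Their proof uses a factorization special to the tangent.

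### New results

Let $q_j$ be the continued fraction denominators of $\alpha$, called simply *denominators* below. For integers $k,\tau\ge1$, let $\mathcal D(k,\tau)$ be the set of irrationals with
$$q_{j+1}/q_k\le(2q_j/q_k)^\tau\qquad\text{for all }j\ge k.$$
Let $\mathcal R$ be the set of $\alpha$ which, for some $\tau$, lie in $\mathcal D(k,\tau)$ for infinitely many $k$. This is a recurrent Diophantine condition, as in [AK].

The set $\mathcal R$ contains every number of bounded type. It also has full measure. Indeed, by ergodicity of the Gauss map, there is $C$ such that almost every $\alpha$ has infinitely many $k$ for which its partial quotients satisfy $a_{k+i}\le C2^{i/2}$ for all $i\ge1$. Since $q_j/q_k\ge2^{(j-k-1)/2}$, this gives $q_{j+1}/q_k\le4C(q_j/q_k)^2$.

**Theorem A.** *Let $\alpha\in\mathcal R$. There is $\sigma>0$ with the following properties.*

1. *Every $L_k:\mathcal A_\rho\to[-\infty,\infty)$ is continuous.*
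2. *Suppose $L_1(A^0)>L_2(A^0)$. There is $N_0$ such that, for all $A,A'$ near $A^0$ and all $N\ge N_0$,*
$$\sup_{\mathbb T^2}u_N\le L_1(A)+N^{-\sigma},\qquad \big|\{u_N<L_1(A)-N^{-\sigma}\}\big|\le e^{-N^\sigma},\tag{1.1}$$
*and $|L_1(A)-L_1(A')|\le C\exp\big(-c\,|\log\|A-A'\||^\sigma\big)$.*
3. *If $L_1(A)>-\infty$ and $\epsilon>0$, then $|\{|u_N-L_1(A)|>\epsilon\}|\le e^{-N^\sigma}$ for all large $N$.*

**Theorem B.** *Let $v$ be real analytic on $\mathbb T^2$. For every $y$ and almost every $(\alpha,x)$, the operator $H_{\alpha,(x,y)}$ is localized on $\{E:L(\alpha,E)>0\}$.*

**Theorem C.** *Let $v(x,y)=f(y)$ be a nonconstant real trigonometric polynomial. The same conclusion holds for every $\alpha\in\mathcal R$, every $y$ and almost every $x$.*

Herman's bound $L\ge\log\lambda$ [H] gives the following consequence.

**Corollary.** *Let $\lambda>1$, $\alpha\in\mathcal R$ and $y\in\mathbb T$. For almost every $x$, the operator with potential $2\lambda\cos2\pi\big(y+jx+\binom j2\alpha\big)$ has pure point spectrum with exponentially decaying eigenfunctions.*

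We do not prove the conjectured positivity of $L$ at small coupling [B, Ch. 15]. Our theorems reduce almost sure localization at small coupling to that conjecture.

### Method

Our argument has a parallel in that of Sadel and Xu [SX] for singular cocycles. They pass to an exterior power of rank one, where norms of products factor exactly and
$$L_1=\int\big(\log\|A_2\|-\log\|A\|\big).$$
They control degeneracies by combining invariance of the measure with the fact that a nonzero analytic function cannot be too small.

We work at a gap in the Lyapunov spectrum, where an exterior power is only approximately of rank one. The obstacle is that $A_n$ is analytic in $x$ only on a strip of width about $1/n$. Analyticity therefore acts separately on about $n$ cells, and a whole cell might be degenerate. Earlier proofs pay a power of $n$ at this point, which large coupling absorbs.

The new observation is Lemma 2. When $n$ is a denominator, one degenerate cell has $n$ disjoint preimages, whose total measure is *independent of $n$*. The mere convergence of $\int u_n$ then rules out such a cell. The resulting induction involves only ratios of scales, so it can start with no rate of convergence.

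## 2. Four lemmas

In this section $\|A\|\le1$, which can be arranged by multiplying $A$ by a scalar. Fix $M\ge2$, and put $h=\min(1,\rho/3)$ and $w_n=\max(u_n,-M)$. The function $w_n$ is continuous and plurisubharmonic, with values in $[-M,0]$, near
$$|\operatorname{Im}x|\le h/n,\qquad|\operatorname{Im}y|\le h.$$
Constants depend only on $\rho$, $M$ and the number $\gamma$ in Lemma 3. Unmarked integrals and suprema are over the real torus.

Submultiplicativity gives, for $m\le N$ and $j\ge0$,
$$w_N\le w_m+M(N-m)/N,\tag{2.1}$$
$$w_N\le\frac1N\sum_{i=0}^{N-1}w_m\circ T^i+\frac{Mm}N,\tag{2.2}$$
$$\log\|A_j\|\le j\sup w_m+Mm.\tag{2.3}$$
For (2.2), cut the product into blocks of length $m$ and average over the $m$ possible offsets.

**Lemma 1.** *Let $\nu\in\{1,2\}$. Let $w$ be continuous and plurisubharmonic, with values in $[-M,0]$, near $\{\zeta\in\mathbb C^\nu:|\operatorname{Im}\zeta_i|\le h\}$. Suppose $w\le b$ on $\mathbb R^\nu$. If a cube $Q\subset\mathbb R^\nu$ of side $\delta\le1$ contains a point $\zeta_0$ with $w(\zeta_0)\ge b-\delta$, then*
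$$|\{\zeta\in Q:w(\zeta)<b-t\}|\le Ce^{-ct/\delta}|Q|\qquad(t>0).$$

*Proof.* The set is empty if $t>M+1$, so we may assume $\delta\le h/10$. The three-lines theorem, applied in each variable, gives $w\le b+(M/h)\sum|\operatorname{Im}\zeta_i|$. Hence there is $C_0$ such that, for every real unit vector $e$,
$$g(s)=\frac{w(\zeta_0+2\delta se)-b-C_0\delta}{(C_0+1)\delta}$$
is subharmonic and nonpositive on $|s|<4$, with $g(0)\ge-1$. Cartan's estimate says that any such function satisfies $|\{s\in[-1,1]:g(s)<-t\}|\le Ce^{-ct}$. This proves the case $\nu=1$. For $\nu=2$, integrate in polar coordinates about $\zeta_0$. ∎

Call a denominator $n$ **$(\epsilon,\ell)$-flat** if
$$\sup\log\|A_j\|\le j\ell+\epsilon n\quad(0\le j\le3n),\qquad \int w_{3n}\ge\ell-\epsilon.$$

**Lemma 2.** *Let $n$ be $(\epsilon,\ell)$-flat, with $|\ell|\le M-1$ and $0<\epsilon<1/27$. Then*
$$|\{u_{2n}<\ell-t\}|\le C\exp(-ct\epsilon^{-1/3})\qquad(0<t<1).$$

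*Proof.* Put $\delta=3\epsilon^{1/3}$. Let $R$ be a rectangle with sides $\delta/(2n)$ in $x$ and $\delta$ in $y$. We claim that $u_{2n}\ge\ell-\delta/2$ somewhere in $R$.

Suppose not. For $z\in T^{-j}R$ with $0\le j<n$, write
$$A_{3n}(z)=A_{n-j}(T^{j+2n}z)\,A_{2n}(T^jz)\,A_j(z).$$
Flatness bounds the outer factors, and gives $w_{3n}(z)\le\ell+\epsilon-\delta/3$.

Since $n$ is a denominator, $\|j\alpha\|_{\mathbb T}\ge1/(2n)$ for $0<j<n$. The sets $T^{-j}R$ therefore have disjoint $x$-projections, and their union has measure $\delta^2/2$. As $w_{3n}\le\ell+\epsilon$ everywhere,
$$\int w_{3n}\le\ell+\epsilon-\delta^3/6<\ell-\epsilon.$$
This contradiction proves the claim.

Now apply Lemma 1 to $w_{2n}(\zeta_1/(2n),\zeta_2)$ with $b=\ell+\epsilon$, and cover $\mathbb T^2$ by such rectangles with total area at most $4$. ∎

The next lemma is a form of the avalanche principle [GS, DK]. We prove it by perturbing the rank-one identity, which also appears in [SX].

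**Lemma 3.** *Let $0<\gamma\le1$, $0<t\le\gamma/30$ and $|\ell|\le M-1$, and let $n$ be large in terms of $\gamma$. Suppose that on $\mathbb T^2$*
$$u_n\le\ell+t,\qquad\|\Lambda^2A_n\|\le e^{n(2\ell-\gamma)}.$$
*Put $G=\{u_{2n}\ge\ell-t\}$ and $\mu=|\mathbb T^2\setminus G|$. Define $\phi=2u_{2n}-u_n$ on $G$ and $\phi=\ell$ elsewhere. Then $|\phi-\ell|\le3t$, and the following hold.*

*(a) If $2\le K\le e^{\gamma n/4}$ and $z_i=T^{in}z\in G$ for $0\le i\le K-2$, then*
$$\Big|Ku_{Kn}(z)-2\sum_{i=0}^{K-2}u_{2n}(z_i)+\sum_{i=1}^{K-2}u_n(z_i)\Big|\le\frac1n.$$

*(b) If $2\le N/n\le e^{\gamma n/5}$, then*
$$\Big|\Big\{u_N<\ell-3t-\frac{Cn}N\Big\}\Big|\le\frac{\mu N}n,\qquad\Big|\int w_N-\int\phi\Big|\le C\Big(\frac nN+\frac{\mu N}n\Big).$$

*Proof.* We have $2u_{2n}\le u_n+u_n\circ T^n$. Thus on $G$, both $u_n$ and $u_n\circ T^n$ are at least $\ell-3t$, and $\ell-3t\le\phi\le\ell+t$.

(a) For $0\le i<K$ let $g_i=A_n(z_i)/\|A_n(z_i)\|$. The singular value decomposition gives $g_i=e_if_i^*+r_i$, where $e_i,f_i$ are unit vectors and
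$$\|r_i\|\le\kappa:=e^{-(\gamma-6t)n}.$$
Also $\|g_{i+1}g_i\|\ge\varepsilon:=e^{-4tn}$, and $K\kappa/\varepsilon^2\le e^{-\gamma n/4}$. The number $\omega_i=|f_{i+1}^*e_i|$ differs from $\|g_{i+1}g_i\|$ by at most $2\kappa$, so $\omega_i\ge\varepsilon/2$.

Expand $g_{K-1}\cdots g_0$. The product of the rank-one parts has norm exactly $\prod\omega_i$. A term containing $s$ remainders loses at most $2s$ of the factors $\omega_i$, so its norm is at most $(4\kappa/\varepsilon^2)^s\prod\omega_i$. Summing,
$$\|g_{K-1}\cdots g_0\|=\big(1+O(K\kappa/\varepsilon^2)\big)\prod_{i=0}^{K-2}\|g_{i+1}g_i\|.$$
Taking logarithms proves (a).

(b) By (a), outside a set of measure at most $(K-1)\mu$,
$$u_{Kn}=\frac1K\sum_{i=0}^{K-1}\phi\circ T^{in}+O(1/K).$$
The same holds for $w_{Kn}$, since $\phi\ge-M$. This proves (b) when $n$ divides $N$. In general, use $\|A_N\|\ge\|A_{n\lceil N/n\rceil}\|$ for the first assertion. For the second, use (2.1) to compare with the two neighbouring multiples of $n$. ∎

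**Lemma 4.** *Let $m\ge1$ and $X\ge2$ be integers, and let $N\ge X^4m$ be a denominator. Then*
$$\sup w_N\le\int w_m+CX^{-1/4}.$$

*Proof.* **Smoothing.** Put $r=hX^{-1/4}$. The Poisson kernel at the centre of the strip $|\operatorname{Im}\zeta|<r$, summed over its two sides, is $\Pi_r(s)=(2r\cosh(\pi s/2r))^{-1}$. Its Fourier transform is $1/\cosh(2\pi r\xi)$. Subharmonicity in each variable gives
$$w_m(x,y)\le F(x,y):=\frac14\sum_{\pm,\pm}\iint w_m\Big(x-s\pm\frac{ir}m,\ y-s'\pm ir\Big)\Pi_{r/m}(s)\Pi_r(s')\,ds\,ds'.$$
Torus means of a plurisubharmonic function are convex in the imaginary parts, so $\int F\le\int w_m+Cr$. Moreover $|F|\le M$ and $|\partial_xF|\le Cm/r$. Finally,
$$F(x,y)=\sum_lF_l(x)e^{2\pi ily},\qquad|F_l|\le b_l:=M/\cosh(2\pi rl),$$
where $\sum b_l\le C/r$ and $\sum|l|b_l\le C/r^2$.

**Removing the dependence on $y$.** By Dirichlet's theorem, choose $1\le p\le X^2m$ with $\|p\alpha\|_{\mathbb T}\le1/(X^2m)$. For $0\le j<X$, the map $T^{jp}$ moves $x$ by at most $1/(Xm)$. Hence
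$$\frac1X\sum_{j<X}F(T^{jp}(x,y))\le g(x)+\frac C{rX},$$
where
$$g=F_0+\sum_{l\ne0}b_l|W_l|,\qquad W_l(x)=\frac1X\sum_{j<X}e^{2\pi il\left(jpx+\binom{jp}2\alpha\right)}.$$
Parseval's identity gives $\int|W_l|\le X^{-1/2}$. Therefore
$$\int g\le\int w_m+CX^{-1/4},\qquad\operatorname{Lip}(g)\le CX^3m/r^2.$$

**Averaging in $x$.** Since $N$ is a denominator, the Denjoy–Koksma inequality gives
$$\frac1N\sum_{j<N}g(x+j\alpha)\le\int g+\frac{\operatorname{Lip}(g)}N\le\int g+CX^{-1/2}.$$
The length-$N$ Birkhoff averages of $F$ and of $X^{-1}\sum_{j<X}F\circ T^{jp}$ differ by at most $2MXp/N\le2M/X$. Now apply (2.2). ∎

## 3. Proof of Theorem A

Let $\alpha\in\mathcal D(k,\tau)$ and $q=q_k$. The definition implies:
$$\text{for every }Y\ge2\text{ there is a denominator in }[Yq,\,Y^{2\tau}q],\tag{3.1}$$
$$\|j\alpha\|_{\mathbb T}\ge2^{-\tau-1}q^{-1}j^{-\tau}\qquad(j\ge1).\tag{3.2}$$

**Proposition 5.** *Suppose $\alpha_0\in\mathcal D(k,\tau)$ for infinitely many $k$, and $L_1(\alpha_0,A^0)>L_2(\alpha_0,A^0)$. Let $\eta>0$. There are $k$, $N_0$, an open interval $J$ on which $q_k$ is constant, and a neighbourhood $\mathcal U$ of $A^0$, with the following properties.*

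*The set $\mathcal F=J\cap\mathcal D(k,\tau)$ contains $\alpha_0$. Every $(\alpha,A)\in\mathcal F\times\mathcal U$ satisfies*
$$|L_1(\alpha,A)-L_1(\alpha_0,A^0)|\le\eta,$$
*and satisfies (1.1) for $N\ge N_0$. The exponent $\sigma\in(0,1)$ depends only on $\tau$.*

*Proof.* Normalize so that $\|A^0\|<1$. Put $\ell_0=L_1(\alpha_0,A^0)$ and $M=|\ell_0|+2$. Choose $\gamma\in(0,1]$ with $2\gamma<L_1-L_2$ at $(\alpha_0,A^0)$.

**Upper bounds.** For every $b>\ell_0$ there is $C_b$ such that, near $(\alpha_0,A^0)$,
$$\sup\log\|A_j\|\le jb+C_b\qquad(j\ge0).\tag{3.3}$$
This is the standard uniform upper bound (cf. Furman [F]). To prove it, choose $m$ and a truncation level with $\int w_m<b$. By (2.2) and unique ergodicity, $\sup w_N<b$ for some $N$. This is an open condition, and (2.3) gives (3.3).

The argument also works for a cocycle with exponent $-\infty$. Applied to $\Lambda^2A$, it gives $n_*$ such that, near $(\alpha_0,A^0)$,
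$$\|\Lambda^2A_n\|\le e^{n(2\ell_0-2\gamma)}\qquad(n\ge n_*).\tag{3.4}$$

**The initial scale.** Set
$$P=26\tau^2,\quad\beta=\frac1{5P},\quad X_s=X_0^{P^s},\quad\epsilon_s=X_s^{-\beta},\quad t_s=\epsilon_s^{1/6}.$$
Choose the integer $X_0$ large in terms of $\rho,M,\gamma,\tau,\eta$ only. In particular, require $3\sum t_s\le\min(\eta,\gamma/10)$.

*After* this choice, take $b=\ell_0+\epsilon_0/6$ in (3.3). Choose $k$ with $\alpha_0\in\mathcal D(k,\tau)$ and
$$q=q_k\ge\max(X_0,\ n_*,\ 2C_b/\epsilon_0).$$
At $(\alpha_0,A^0)$ we have $\int w_{3q}\ge\ell_0$, by subadditivity. Thus $q$ is $(\epsilon_0,\ell_0)$-flat on a neighbourhood $J\times\mathcal U$. Shrink it so that $q_k$ is constant, $\|A\|\le1$ and (3.4) holds. Fix $(\alpha,A)\in\mathcal F\times\mathcal U$.

**The induction.** Starting from $n_0=q$, we construct $(\epsilon_s,\ell_s)$-flat denominators $n_s$ such that
$$\max(q,X_s^\beta)\le n_s\le X_sq,\qquad|\ell_{s+1}-\ell_s|\le3t_s.$$

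Suppose $n=n_s$ has been constructed, and write $X=X_s$. By flatness and (3.4), Lemma 3 applies with $\ell=\ell_s$ and $t=t_s$. Lemma 2 gives $\mu\le C\exp(-cX^{\beta/6})$. Define $\ell_{s+1}=\int\phi$, so that $|\ell_{s+1}-\ell_s|\le3t_s$.

Since $n\ge X^\beta$, Lemma 3(b) covers every $N$ with $X\le N/n\le X^{2P}$. For these $N$ it gives
$$\Big|\int w_N-\ell_{s+1}\Big|\le\frac CX,\qquad|\{u_N<\ell_s-4t_s\}|\le\exp(-X^{\beta/7}).\tag{3.5}$$

Put $m=Xn\le X^2q$. By (3.1), choose denominators
$$N'\in[X^6q,\,X^{12\tau}q],\qquad n_{s+1}\in[X^{13\tau}q,\,X^Pq].$$
Lemma 4 and (3.5) give $\sup w_{N'}\le\ell_{s+1}+CX^{-1/4}$. Since $N'\le n_{s+1}/X$, inequality (2.3) yields
$$\log\|A_j\|\le j\ell_{s+1}+CX^{-1/4}n_{s+1}\qquad(j\le3n_{s+1}).$$
Also $\int w_{3n_{s+1}}\ge\ell_{s+1}-C/X$, by (3.5). As $\epsilon_{s+1}=X^{-1/5}$, the denominator $n_{s+1}$ is $(\epsilon_{s+1},\ell_{s+1})$-flat. No constant in this step depends on $q$, so the order of choices above is legitimate.

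**All large scales.** The levels converge to some $\ell_\infty$, with $|\ell_s-\ell_\infty|\le Ct_s$ and $|\ell_0-\ell_\infty|\le\eta$. For large $N\ge q^2$, choose $s$ with $X_s^2q\le N<X_{s+1}^2q$. Then (3.5) applies, and $X_s\ge N^{1/(4P)}$. By (2.3),
$$\sup u_N\le\ell_s+\epsilon_s+M/X_s.$$
This proves (1.1) with $\sigma=\beta/(30P)$ and with $\ell_\infty$ in place of $L_1$. Kingman's theorem then identifies $\ell_\infty=L_1(\alpha,A)$. ∎

*Proof of Theorem A.* (1) Put $S_k=L_1+\dots+L_k=L_1(\Lambda^kA)$ and $S_0=0$. Each $S_k$ is upper semicontinuous, being an infimum of continuous truncated integrals. In particular it is continuous wherever it equals $-\infty$.

If $L_k>L_{k+1}$ at $A^0$, then $\Lambda^kA^0$ has a gap after its top exponent. So $S_k$ is continuous at $A^0$ by Proposition 5.

Any other $k\ge1$ with $S_k(A^0)$ finite lies between two consecutive gap indices $i<k<j$, where we count $0$ as a gap index. Concavity in the index gives
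$$S_k\ge\frac{(j-k)S_i+(k-i)S_j}{j-i},$$
with equality at $A^0$. Thus $S_k$ is also lower semicontinuous there.

Taking differences proves continuity of the finite exponents. If exactly $r<d$ exponents are finite at $A^0$, then $L_{r+1}=S_{r+1}-S_r\to-\infty$ as $A\to A^0$. This handles the remaining ones.

(2) Only the modulus of continuity remains. Keep the normalization of Proposition 5. For large $n$, apply Lemma 3(b) with $\ell=L_1(A)$, $t=n^{-\sigma}$ and $N=n\lceil e^{n^\sigma/2}\rceil$. Together with (1.1) at scales $n$, $2n$ and $N$, it gives
$$\Big|L_1(A)-\int\phi_A\Big|\le Ce^{-cn^\sigma}.$$
Suppose $\|A-A'\|\le e^{-(2M+1)n}$. On $G_A\cap G_{A'}$, the products of lengths $n$ and $2n$ have norm at least $e^{-2Mn}$. Since $\|A_j-A_j'\|\le j\|A-A'\|$ on $\mathbb T^2$, we get $|\phi_A-\phi_{A'}|\le Ce^{-n}$ there. The complement has measure at most $2e^{-n^\sigma}$. Now take $n$ as large as possible.

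(3) The upper deviation is excluded by (3.3). For the lower deviation, let $k\ge1$ be the first gap index. Apply (1.1) to $\Lambda^kA$ and use $\|A_N\|^k\ge\|\Lambda^kA_N\|$. ∎

## 4. Semi-algebraic tools

The use of semi-algebraic sets and steep lines follows [BG, BGS]. A set has *complexity at most* $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. We use three standard facts.

**(F1)** A set defined by a fixed first-order formula from sets of complexity at most $B$ has complexity at most $B^C$. Real parameters are allowed and do not affect $C$. A subset of $\mathbb R$ of complexity at most $B$ is a union of at most $B^C$ intervals or points. See [BPR, Ch. 14].

**(F2)** If a subset of a unit square has complexity at most $B$ and contains no square of the $1/R$-grid, then it meets at most $B^CR$ grid squares. Indeed, every square it meets also meets the zero set of a nonzero defining polynomial, and the $2/R$-neighbourhood of these zero sets has area at most $B^C/R$ in the unit square [W].

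**(F3)** Under (3.2), every orbit segment of $T$ of length $N$ has discrepancy at most $CN^{-c}$ with respect to rectangles. The constants depend only on $q$ and $\tau$. This follows from Weyl's inequality and the Erdős–Turán–Koksma inequality.

At scale $n$, a tilde means that $v$ has been replaced by a polynomial of degree $O(n^2)$ that approximates it within $e^{-n^2}$ on $[0,1]^2$, evaluated at fractional parts. For bounded $E$ and $j\le2n$, this changes $u_j$ by at most $e^{Cn-n^2}$.

The fractional parts of $T^jz$ for $|j|\le n^C$ are affine on the cells of an arrangement of polynomially many planes in $(\alpha,x,y)\in[0,1)^3$. Hence conditions on the norms or eigenvalues of the resulting matrices define sets of complexity polynomial in $n$.

**Lemma 6.** *There is an absolute constant $C_*$ with the following property. Let $N$ be an integer, and let $S\subset[0,1)^2$ have complexity at most $B\le N$ and contain no vertical segment of length $N^{-C_*}$. Call a slope* exceptional *if $S$ contains a segment of that slope whose horizontal projection has length $N^{-4}$.*

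*(a) The exceptional slopes contain no interval of length $1$. In particular, at most $B^C$ integers are exceptional.*

*(b) For an integer $j$ with $N\le|j|\le2N$ and any real $a$, the set $\{x:(x,\{jx+a\})\in S\}$ has measure at most $B^C/N$. If $j$ is not exceptional, its measure is at most $B^C/N^3$.*

*Proof.* (a) Put $\eta=N^{-C_*}$. Each vertical section of $S$ has at most $b=\lceil B^C\rceil$ components. So the vertical $\eta$-neighbourhood of $S$ has area at most $3b\eta$.

Suppose an interval of length $1$ consists of exceptional slopes. Choose $m=2bN^4$ corresponding segments with $1/m$-separated slopes. Their vertical $\eta$-neighbourhoods each have area $2\eta N^{-4}$, and any two intersect in area at most $4\eta^2m$. Thus
$$3b\eta\ge4b\eta-2\eta^2m^3,$$
which is false for large $C_*$. The assertion about integers follows from (F1).

(b) By (F2), $S$ meets at most $B^CN$ squares of the $1/N$-grid. Each contributes measure $O(N^{-2})$, which gives the first bound. The graph of $\{jx+a\}$ consists of $O(N)$ segments, each meeting $S$ in at most $B^C$ pieces. If $j$ is not exceptional, each piece projects to length at most $N^{-4}$. ∎

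## 5. Large deviations on every fibre

This section is needed only for Theorem C. We start far out in the complex strip, where the cocycle is close to rank one after rescaling, and continue an estimate back to the real torus.

**Proposition 7.** *Let $f$ and $\alpha$ be as in Theorem C, and let $L(\alpha,E)>0$ on a compact interval $I$. There is $\sigma'>0$ such that, for all large $N$, all $E\in I$ and* **every** *$x$,*
$$|\{y:u_N(x,y)<L-N^{-\sigma'}\}|\le e^{-N^{\sigma'}}.$$

*Proof.* Choose $\theta_0>0$ with $|f(y+i\theta_0)-E|\ge3$ for all real $y$ and all $E\in I$. Consider the potentials $v=f(y+i\theta)$, $0\le\theta\le\theta_0$.

Their exponent $L=L(E,\theta)$ is convex and even in $\theta$. By Theorem A it is therefore bounded below by some $\gamma\in(0,1]$. By compactness, (1.1) holds uniformly in $(E,\theta)$. Lemmas 1 and 3 apply after dividing the cocycles by a common constant, and truncation is unnecessary because the original determinants equal $1$.

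For large $n$ define
$$D_n(x)=L+n^{-\sigma}-\int u_n(x,y)\,dy\ge0.$$
If $D_n(x)\le1$, every $y$-interval of length $\sqrt{D_n(x)}$ contains a point where $L+n^{-\sigma}-u_n\le\sqrt{D_n(x)}$. Lemma 1 gives
$$|\{y:u_n(x,y)<L-t\}|\le C\exp\big(-ct/\sqrt{D_n(x)}\big),\tag{5.1}$$
with right side $0$ when $D_n(x)=0$. Put $\Delta(\theta)=\limsup_n\sup_{x,E}D_n(x)$.

**Claim.** *There are $\delta_0,c_0>0$, independent of $\theta$, such that $\Delta(\theta)<\delta_0$ implies $\sup_{x,E}D_N(x)\le N^{-c_0}$ for all large $N$.*

*Bad fibres are rare.* The set $Z=\{\tilde u_m<L-2m^{-\sigma}\}$ has complexity $m^C$ and measure at most $e^{-m^\sigma}$. Let $Y_m$ be the set of $x$ whose section in $Z$ contains an interval of length $e^{-m^\sigma/2}$. By (F1), $Y_m$ consists of at most $m^{C_1}$ intervals, of total length at most $e^{-m^\sigma/2}$. The other sections have measure at most $m^Ce^{-m^\sigma/2}$, so
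$$D_m(x)\le Cm^{-\sigma}\qquad(x\notin Y_m).\tag{5.2}$$

*A recursion.* Put $p=C_1+2$, and fix an integer $K\ge2$ with $\log4/\log K\le\sigma/(2p)$. Let $m=2n$ be large. Apply Lemma 3(a) to $2K$ blocks, with $\ell=L$ and $t=\gamma/30$. When all $z_i$ lie in $G$, it gives, together with the upper bound in (1.1),
$$L-u_{Km}(z)\le\frac1K\sum_{i=0}^{2K-2}\big(L+m^{-\sigma}-u_m(z_i)\big)+Cm^{-\sigma}.$$
The summands are nonnegative everywhere, and the left side is always at most $L$. Integrate in $y$, using (5.1) for the excluded points. With $x_i=x+in\alpha$, we obtain
$$D_{Km}(x)\le\sum_{i=0}^{2K-2}\Big(\frac{D_m(x_i)}K+Ce^{-c/\sqrt{D_m(x_i)}}\Big)+Cm^{-\sigma}.$$
Choose $\delta_0<1$ so that $Ce^{-c/\sqrt D}\le D/K$ for $0<D\le\delta_0$. If $\Delta(\theta)<\delta_0$, then for all large even $m$,
$$D_{Km}(x)\le\frac2K\sum_{i=0}^{2K-2}D_m(x+in\alpha)+Cm^{-\sigma}.$$

Iterate this $s$ times. An integer has at most $2^s$ representations $\sum_{r<s}i_rK^r$ with $0\le i_r\le2K-2$, since each digit is determined modulo $K$ by the preceding ones. Hence
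$$D_{K^sm}(x)\le(4/K)^s\sum_{0\le i<2K^s}D_m(x+in\alpha)+C4^sm^{-\sigma}.\tag{5.3}$$

*Choice of scales.* Given large $N$, take $s$ with $K^s\le N^{1-1/p}<K^{s+1}$, and take an even $m$ with $|m-N/K^s|\le1$. Then $m\asymp N^{1/p}$ and $4^s\le N^{\sigma/(2p)}$. By (3.2), the points in (5.3) visit each interval of $Y_m$ at most once. Thus (5.2) gives
$$D_{K^sm}(x)\le C4^s\big(m^{C_1}K^{-s}+m^{-\sigma}\big)\le CN^{-\sigma/(2p)}.$$
The matrices and their inverses are bounded, so $|u_N-u_{K^sm}|\le C/m$. The claim follows.

**Continuation.** At $\theta_0$, the map $g\mapsto(E-v-g)^{-1}\circ T^{-1}$ is a contraction of the closed unit ball of $C(I\times\mathbb T^2)$. Its fixed point satisfies
$$A(z)\binom1{g(z)}=(E-v(z)-g(z))\binom1{g(Tz)}.$$
So $\int\log|E-v-g|$ is a positive Lyapunov exponent, and hence equals $L$. The function $u_n$ is at least the Birkhoff average of $\log|E-v-g|$ minus $1/n$. These averages converge uniformly in $(E,z)$, by unique ergodicity and compactness. Therefore $\Delta(\theta_0)=0$.

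The functions $L$ and $\int u_n\,dy$ are convex in $\theta$ and uniformly bounded on a neighbourhood of $[0,\theta_0]$. They are thus uniformly Lipschitz, and $\Delta$ is continuous. By the claim, $\Delta$ takes no value in $(0,\delta_0)$. Hence $\Delta(0)=0$. The claim at $\theta=0$, together with (5.1), proves the proposition with $\sigma'=c_0/5$. ∎

## 6. Proofs of Theorems B and C

Let $\alpha_0\in\mathcal R$ and $\ell=L(\alpha_0,E_0)>0$, and put $\epsilon=\ell/100$. Proposition 5 gives a set $\mathcal F=J\cap\mathcal D(k,\tau)$ containing $\alpha_0$ and a bounded open interval $I\ni E_0$. On $\mathcal F\times\bar I$, estimate (1.1) is uniform and $|L-\ell|\le\epsilon$.

We may take $I$ and $J$ to have rational endpoints. Countably many such sets then cover $\{(\alpha,E):\alpha\in\mathcal R,\ L(\alpha,E)>0\}$, so it suffices to treat one of them. For Theorem C, replace $\mathcal F$ by $\{\alpha_0\}$ and decrease $\sigma$ so that $\sigma\le\sigma'$.

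Fix $y$ and write $z=(x,y)$. Let $\psi$ be a nonzero polynomially bounded solution with energy $E\in I$, normalized by $|\psi(0)|^2+|\psi(-1)|^2=1$. Throughout, $n$ is large.

**Step 1: good sites.** Call $j$ *$n$-good* if $u_{2n}(T^{j-n}z)\ge\ell-4\epsilon$. Write $P_{[a,b]}=\det(E-H_{[a,b]})$, where $H_{[a,b]}$ is the restriction to $[a,b]$. Cramer's rule gives
$$P_{[a,b]}\psi(j)=P_{[j+1,b]}\psi(a-1)+P_{[a,j-1]}\psi(b+1)\qquad(a\le j\le b).$$
Up to sign, the entries of $A_{2n}(T^{j-n}z)$ are the $P_{[a,b]}$ with $a\in\{j-n,j-n+1\}$ and $b\in\{j+n-2,j+n-1\}$. Choose the largest entry. Bound the determinants on the right by $Ce^{n(\ell+2\epsilon)}$, using (1.1). At every $n$-good site this yields
$$|\psi(j)|\le e^{-\ell n/2}\max_{|i-j|\le n+1}|\psi(i)|.\tag{6.1}$$

Define
$$\mathcal B_n(\alpha,E)=\{z':\tilde u_{2n}(T^{-n}z')<\ell-3\epsilon\}.$$
This set has complexity $n^C$, jointly in $(\alpha,E,z')$. For $(\alpha,E)\in\mathcal F\times I$ its measure is at most $e^{-n^\sigma}$. If $|E-E'|\le e^{-cn^2}$ and $T^jz\notin\mathcal B_n(\alpha,E')$, then $j$ is $n$-good for $E$.

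**Step 2: approximating the energy.** By (F2), the complement of $\mathcal B_{n^2}(\alpha,E)$ contains a square of side $n^{-C}$. By (F3), there are therefore $n^2$-good sites
$$j_-\in[-n^{C_2},-2],\qquad j_+\in[2,n^{C_2}],$$
where $C_2$ does not depend on $\alpha,z,E,\psi$. By (6.1), $|\psi(j_-)|+|\psi(j_+)|\le e^{-\ell n^2/3}$. The restriction of $\psi$ to $(j_-,j_+)$ is thus an approximate eigenvector of norm at least $1$.

Let $\mathcal E_n(\alpha,z)$ consist of all eigenvalues in $I$ of all matrices $\tilde H_{[a,b]}$ with $|a|,|b|\le n^{C_2}$. It has at most $n^C$ elements. Since $I$ is open, we have shown that
$$\operatorname{dist}(E,\mathcal E_n(\alpha,z))\le e^{-cn^2}\qquad\text{for all large }n.\tag{6.2}$$

**Step 3: eliminating double resonances.** The set
$$S=\{(\alpha,z,z'):z'\in\mathcal B_n(\alpha,E')\text{ for some }E'\in\mathcal E_n(\alpha,z)\}$$
does not depend on $E$ or $\psi$, and has complexity at most $B=n^{C_3}$. Let $N=n^{C_4}$, with $C_4$ a large integer. We claim that the event
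$$(\alpha,z,T^jz)\in S\quad\text{for some }N\le|j|\le2N\tag{6.3}$$
has measure at most $B^CN^{-c}$, with $C,c$ independent of $C_4$. The measure is taken in $(\alpha,x)\in\mathcal F\times\mathbb T$ for Theorem B, and in $x$ for Theorem C.

Put $\eta=e^{-n^\sigma/3}$. Call $x'$ *thick* for $(\alpha,z)$ if $\{y':(\alpha,z,(x',y'))\in S\}$ contains an interval of length $\eta$. For $\alpha\in\mathcal F$, the thick points have measure at most $n^Ce^{-n^\sigma}/\eta<\eta$. In the setting of Theorem C there are no thick points, by Proposition 7 and because $T^n$ translates fibres onto fibres.

*Thick points (Theorem B only).* Fix $z$. Consider the pairs $(\alpha,x')$ such that $x'$ is thick for $(\alpha,z)$ and the thick set for $(\alpha,z)$ contains no interval of length $\eta$. They form a set of complexity $B^C$ with no vertical segment of length $\eta$. This set includes every thick pair with $\alpha\in\mathcal F$.

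Apply Lemma 6 to the lines $\alpha\mapsto x+j\alpha$. At most $B^C$ values of $j$ are exceptional. So the set of $\alpha\in\mathcal F$ for which some $\{x+j\alpha\}$, $N\le|j|\le2N$, is thick has measure at most $B^C/N$.

*Other points.* Fix $\alpha\in\mathcal F$. For $\xi\in[0,1)$, let $S_\xi$ be the set of $(x,y')$ such that $(\alpha,z,(\{x+\xi\},y'))\in S$ and $\{x+\xi\}$ is not thick for $(\alpha,z)$. Lemma 6 applies to every $S_\xi$. The remaining part of (6.3) is
$$\Big(x,\ \big\{y+jx+\tbinom j2\alpha\big\}\Big)\in S_{\{j\alpha\}}.$$

We count the $j$ that are exceptional for $S_{\{j\alpha\}}$. The sets
$$\Sigma_\pm=\{(\xi,s)\in[0,1)\times[1,2]:\pm Ns\text{ is exceptional for }S_\xi\}$$
have complexity $B^C$. By Lemma 6(a), they contain no vertical segment of length $1/N$.

Put $R=\lfloor N^c\rfloor$ with $c>0$ small. By (F2), each $\Sigma_\pm$ meets at most $B^CR$ squares of the $1/R$-grid. By (F3), each square contains at most $CN/R^2$ of the points $(\{j\alpha\},|j|/N)$. So at most $B^CN/R$ values of $j$ are exceptional. Lemma 6(b) bounds the total measure in $x$ by
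$$\frac{B^CN}R\cdot\frac{B^C}N+CN\cdot\frac{B^C}{N^3}.$$
With Fubini's theorem, this proves the claim.

**Step 4: decay.** Choose $C_4$ so that $B^CN^{-c}\le n^{-2}$. By the Borel–Cantelli lemma, for almost all parameters (6.3) fails for all large $n$. Fix such parameters, and any $E$ and $\psi$ as above. By (6.2) and Step 1, every site with $N\le|j|\le2N$ is $n$-good once $n$ is large.

For $5N/4\le|j|\le7N/4$, iterate (6.1) $\lfloor N/(4n+4)\rfloor$ times and use the polynomial bound on $\psi$. This gives
$$|\psi(j)|\le N^{O(1)}e^{-\ell N/10}.$$
As $n$ varies, these ranges cover all large $|j|$. Hence $\psi$ decays exponentially. ∎
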